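\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,vmargin=2.5cm,hmargin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\p{\partial}
\def\cL{{\mathcal L}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cH{{\mathcal H}}
\def\cQ{{\mathcal Q}}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title[The 3D Muskat problem with slope at most one]{Global well-posedness and decay of the three-dimensional Muskat problem with slope at most one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the interface between two fluids of equal viscosity and different densities in a three-dimensional porous medium, in the stable regime. We prove that every bounded Lipschitz graph of slope at most $1$ gives rise to a global solution, which is smooth for positive times and whose slope decays. This solution is unique among weak solutions of slope at most $1$, and the flow is a contraction in $L^2$. The best previous bound on the slope was $5^{-1/2}$, the value beyond which the kernel of the linearized equation changes sign.
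\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and prior results}
The Muskat problem describes two immiscible fluids, such as oil and water, moving through a porous medium. A basic question is how steep the interface between them may be if it is to stay regular forever. In this paper we study this question in three dimensions.

The fluids have constant densities $\rho^\pm$ and fill the regions
$$
\Omega^\pm(t)=\{(x,x_3)\in\RR^2\times\RR,\;\;\pm(x_3-f(x,t))>0\}.
$$
Taking the viscosities, the permeability and gravity equal to $1$, the velocity $u$, the pressure $\mathsf p$ and the density $\rho$ satisfy
$$
u+\nabla \mathsf p=-\rho e_3,\qquad \nabla\cdot u=0,\qquad \p_t\rho+\nabla\cdot(\rho u)=0.
$$
We work in the Rayleigh--Taylor stable case and normalize $\rho^--\rho^+=4\pi$. With $\delta_hg(x)=g(x+h)-g(x)$, the contour equation of C\'ordoba \& Gancedo \cite{CG07} is
\begin{equation}\label{eq:muskat}
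\p_tf=\text{P.V.}\int_{\RR^2}\frac{h\cdot\delta_h\nabla f}{(|h|^2+(\delta_hf)^2)^{3/2}}\,dh .
\end{equation}
It is invariant under the scaling $f\mapsto r^{-1}f(rx,rt)$, so the slope $\|\nabla f\|_{L^\infty}$ is a critical quantity.

We will use two other known forms of \eqref{eq:muskat} (see \cite{CCGRS,Cam3D}). Put
$$
\hat h=\frac h{|h|},\qquad \Delta_hg=\frac{\delta_hg}{|h|},\qquad E_hg=\Delta_hg-\hat h\cdot\nabla g,
$$
and
$$
q=\Delta_hf,\quad p=\hat h\cdot\nabla f,\quad \alpha=q-p=E_hf,\quad \Phi(q)=\frac q{\sqrt{1+q^2}},\quad a(q)=\Phi'(q)=\frac1{(1+q^2)^{3/2}}.
$$
Along each ray $h=re$, $e\in S^1$, the quantity $p$ is constant and
\begin{equation}\label{eq:ray}
\hat h\cdot\delta_h\nabla f=\alpha+r\p_r\alpha .
\end{equation}
Therefore the truncated flux $J_r(f)=\int_{|h|<r}|h|^{-2}h\,\Phi(q)\,dh$ of a Lipschitz function satisfies
\begin{equation}\label{eq:annulus}
\nabla\cdot(J_{r_2}-J_{r_1})=\int_{r_1<|h|<r_2}\frac{h\cdot\delta_h\nabla f}{|h|^3}a(q)\,dh
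=\int_{r_1<|h|<r_2}\frac{\alpha\,a(q)}{|h|^2}\,dh+\Big[\int_{S^1}\Phi(\Delta_{re}f)\,de\Big]_{r=r_1}^{r=r_2}.
\end{equation}
Here $\alpha a=qa-p(a-1)-p$, the function $p$ is odd in $h$, and $|a-1|\le C|q|\le C\|f\|_{L^\infty}/|h|$. Hence, for $f\in W^{1,\infty}$, the distribution $\mathcal N(f)=\lim_{r\to\infty}\nabla\cdot J_r(f)$ exists and
\begin{equation}\label{eq:tail}
\|\mathcal N(f)-\nabla\cdot J_r(f)\|_{L^\infty}\le Cr^{-1}\|f\|_{L^\infty}(1+\|\nabla f\|_{L^\infty}).
\end{equation}
We say that $f\in C(\RR^2\times[0,T])\cap L^\infty(0,T;W^{1,\infty})$ is a \emph{weak solution} with initial datum $f_0$ if
\begin{equation}\label{eq:weak}
\p_tf=\mathcal N(f)\ \text{ in }\mathcal D'(\RR^2\times(0,T)),\qquad f(\cdot,0)=f_0.
\end{equation}
If $f$ is smooth, letting $r_1\to0$ and $r_2\to\infty$ in \eqref{eq:annulus} shows that \eqref{eq:muskat} and \eqref{eq:weak} both read
\begin{equation}\label{eq:L}
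\p_tf=\cL f,\qquad\text{where}\quad \cL g=\text{P.V.}\int_{\RR^2}E_hg\;a(\Delta_hf)\frac{dh}{|h|^2}.
\end{equation}

The problem is locally well posed in subcritical spaces \cite{CG07,NP,MP}, and also for data whose gradient has small local oscillation \cite{CNX,XCCHN}. Global solutions are known under smallness conditions in the Wiener algebra \cite{CCGRS}, in $\dot B^1_{\infty,1}$ \cite{Ng} and in $\dot H^2$ \cite{GL,AN}. None of these conditions follows from a bound on the slope. Some restriction is needed, since steep graphs can turn over in finite time \cite{CCFGL}.

In two dimensions, C\'ordoba \& Gancedo \cite{CG09} proved a maximum principle for slopes less than $1$. Under the same hypothesis, Constantin, C\'ordoba, Gancedo \& Strain \cite{CCGS} constructed global weak solutions, and Cameron \cite{Cam2D} constructed classical ones, using the continuation criterion of Constantin, Gancedo, Shvydkoy \& Vicol \cite{CGSV}. Alonso-Or\'an \& Granero-Belinch\'on \cite{AG} carried the pointwise method over to a medium with a permeability jump. In that problem the equation for the slope contains terms without a sign. They absorb these terms, for small data, into the dissipation at the point where the slope is largest, and so obtain exponential decay and global Lipschitz solutions.

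In three dimensions much less is known. Constantin, C\'ordoba, Gancedo, Rodr\'iguez-Piazza \& Strain \cite{CCGRS} obtained the maximum principle and global weak solutions for slopes less than $1/3$. Cameron \cite{Cam3D} obtained unique global classical solutions for slopes less than $5^{-1/2}\approx0.447$. As far as we know this is the best available bound, even for the maximum principle alone. It has a structural origin. The linearization of \eqref{eq:L} has the kernel $K|h|^{-3}$, with
\begin{equation}\label{eq:K}
K=a(q)+(q-p)a'(q)=\frac{1+3pq-2q^2}{(1+q^2)^{5/2}},
\end{equation}
and $K\geq0$ for all $|p|,|q|\le M$ exactly when $M\le5^{-1/2}$. The maximum principle, the regularity and the uniqueness in \cite{Cam3D} all rest on this sign. In two dimensions a better kernel is found by integrating by parts with \eqref{eq:ray}. In three dimensions \eqref{eq:ray} says nothing about the component of $\nabla f$ transversal to the ray. (The one-phase problem is different: it has a comparison principle for every slope \cite{DGN,STT}.)

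Our purpose is to reach slope $1$ in three dimensions, although $K$ then takes both signs. As in \cite{AG}, we evaluate the equation at extremal points and let the dissipation pay for the terms without a sign. Here this is done by an exact identity instead of a smallness assumption.

\subsection{Main results}
By a \emph{smooth periodic solution} we mean one that is $L\ZZ^2$-periodic for some $L>0$ and lies in $C^1([0,T];C^k)$ for all $k$. The constants below do not depend on $L$. Our first result is the maximum principle, with a rate of decay.

\begin{theorem}\label{teo1}
Let $f$ be a smooth periodic solution of \eqref{eq:muskat} with nonconstant datum $f_0$ such that $\|\nabla f_0\|_{L^\infty}<1$. Then, for a universal constant $\mu>0$,
\begin{equation}\label{eq:decay1}
\inf f_0\le f\le\sup f_0,\qquad \|\nabla f(t)\|_{L^\infty}\le\Big(\frac1{\|\nabla f_0\|_{L^\infty}}+\frac{\mu t}{\osc f_0}\Big)^{-1},
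\end{equation}
and
\begin{equation}\label{eq:decay2}
\|\nabla f(t)\|_{L^\infty}\le\|\nabla f_0\|_{L^\infty}e^{-\mu t/L}.
\end{equation}
\end{theorem}

The second result shows that the slope controls all the derivatives.

\begin{theorem}\label{teo2}
Let $f$ be a smooth periodic solution of \eqref{eq:muskat} on $[0,T]$ with $|\nabla f|\le1$. Then
\begin{equation}\label{eq:smoothing}
\|\nabla^kf(t)\|_{L^\infty}\le C_k\,t^{1-k},\qquad 0<t\le T,\quad k\ge2,
\end{equation}
where $C_k$ depends only on $k$.
\end{theorem}

The third result takes the place of the comparison principle. It requires neither smoothness nor decay at infinity.

\begin{theorem}\label{teo3}
Let $f,g$ be weak solutions on $[0,T]$ with $|\nabla f|\le1$, $|\nabla g|\le1$ and $f_0-g_0\in L^2(\RR^2)$. Then
$$
\|f(t)-g(t)\|_{L^2(\RR^2)}\le\|f_0-g_0\|_{L^2(\RR^2)},\qquad 0\le t\le T.
$$
\end{theorem}

Together they give our main result.

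\begin{theorem}\label{teo4}
Let $f_0\in W^{1,\infty}(\RR^2)$ satisfy
$$
\|\nabla f_0\|_{L^\infty}\le1.
$$
Then there is exactly one global weak solution with datum $f_0$ and $|\nabla f|\le1$. It is smooth for $t>0$, and it satisfies \eqref{eq:smoothing} and, unless it is constant, \eqref{eq:decay1}. If $f_0$ is $L\ZZ^2$-periodic, it also satisfies \eqref{eq:decay2}.
\end{theorem}

On functions of $x_1$ alone, $\mathcal N$ is the two-dimensional Muskat operator, as one sees by integrating in $h_2$. Thus Theorem \ref{teo3} also shows that the weak solutions of \cite{CCGS} are unique among weak solutions of slope at most $1$. The uniqueness statements in \cite{CGSV,Cam2D,Cam3D,XCCHN} concern more regular solutions. We do not claim that the value $1$ is optimal. We also note that we take $f_0$ bounded, whereas \cite{Cam3D} allows sublinear growth.

\subsection{Notation}
Norms of vectors and tensors are Euclidean, $B_r(x)$ is the open disc, and $\osc g=\sup_{x,y}|g(x)-g(y)|$. The letters $c,C$ denote positive constants, universal unless we say otherwise. We write
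$$
\cD[g](x)=\int_{\RR^2}|\delta_hg(x)|^2\frac{dh}{|h|^3},\qquad \cE[g](x)=\int_{\RR^2}|E_hg(x)|^2\frac{dh}{|h|^3}.
$$
We often use the identity
\begin{equation}\label{eq:carre}
g\cdot\cL g=\cL\frac{|g|^2}2-\frac12\int_{\RR^2} a(q)|\delta_hg|^2\frac{dh}{|h|^3},
\end{equation}
and the fact that $\cL g\le0$ at a global maximum of a scalar function $g$. If $g$ is $C^1$ and periodic in $x$, then $M(t)=\max_xg(x,t)$ is Lipschitz and, for almost every $t$, $M'(t)=\p_tg(x_t,t)$ at any maximum point $x_t$ (see \cite{CG09,AG}). Differential inequalities are meant almost everywhere in time.

\subsection{Plan of the paper}
Section 2 contains a Bochner-type identity for $|\nabla f|^2$ and the proof of Theorem \ref{teo1}. In Section 3 we localize this identity to find, near every point, a scale at which the interface is flat, and we deduce Theorem \ref{teo2}. In Section 4 we show that the quadratic form with kernel \eqref{eq:K} is nonnegative and prove Theorem \ref{teo3}. In Section 5 we prove Theorem \ref{teo4} by vanishing viscosity and approximation of the datum.

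\section{Decay in $W^{1,\infty}$}
We begin with a variant of the nonlinear lower bound of Constantin \& Vicol \cite{CV}.

\begin{lemma}\label{lem:lower}
If $g$ is a smooth, periodic, nonconstant, tensor-valued function, then at every point
$$
\frac{|\nabla g|^3}{2\osc g}\le\cE[g]\le\cD[\nabla g].
$$
\end{lemma}

\begin{proof}
We have $|E_hg|^2\ge\frac12|\hat h\cdot\nabla g|^2-(\osc g)^2|h|^{-2}$. Integrating over $|h|>r$ gives
$$
\cE[g]\ge\frac{\pi|\nabla g|^2}{2r}-\frac{2\pi(\osc g)^2}{3r^3},
$$
and the first inequality follows with $r=2\osc g/|\nabla g|$. For the second, write $E_hg=\int_0^1\hat h\cdot\delta_{sh}\nabla g\,ds$. Minkowski's inequality gives $\cE[g]^{1/2}\le\cD[\nabla g]^{1/2}\int_0^1s^{1/2}ds$.
\end{proof}

The next lemma is the core of the paper. We subtract an exact derivative along each ray and complete a square, as in the classical proof of Hardy's inequality.

\begin{lemma}\label{lem:bochner}
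Let $f$ be smooth and periodic, and put $U=\nabla f$,
$$
m=\frac{3q}{1+q^2},\qquad \nu=3-\frac32m\alpha,\qquad S=\delta_hU+\alpha\,(mU-\nu\hat h).
$$
Then $U\cdot\nabla(\cL f)=\cL(|U|^2/2)-\cH$, where
\begin{equation}\label{eq:bochner}
\cH=\frac12\int_{\RR^2}a(q)\Big\{|S|^2+m^2\alpha^2\Big[2-q^2-|U|^2+\frac34(p+q)^2\Big]\Big\}\frac{dh}{|h|^3}.
\end{equation}
If moreover $\|\nabla f\|_{L^\infty}\le1$, then $\cH\ge c\,\cE[f]$ at every point.
\end{lemma}

\begin{proof}
Since $a'=-ma$, we have
$$
\nabla(\cL f)=\cL U-\int a\,m\alpha\,\delta_hU\frac{dh}{|h|^3}.
$$
By \eqref{eq:carre}, $U\cdot\nabla(\cL f)=\cL(|U|^2/2)-\cH$ with
\begin{equation}\label{eq:H0}
\cH=\int a\Big[\frac12|\delta_hU|^2+m\alpha\,U\cdot\delta_hU\Big]\frac{dh}{|h|^3}.
\end{equation}
In polar coordinates $|h|^{-3}dh=r^{-2}dr\,de$. The function $\alpha$ is bounded, and $\alpha=O(r)$ as $r\to0$. Hence, for every smooth $W$,
\begin{equation}\label{eq:null}
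\int r^2\p_r\Big(\frac{W(q)\alpha^2}{r}\Big)\frac{dh}{|h|^3}=0 .
\end{equation}
Take $W=\frac32a$. By \eqref{eq:ray},
$$
r^2\p_r\Big(\frac{3a\alpha^2}{2r}\Big)=a\Big[\nu\alpha\,\hat h\cdot\delta_hU-\Big(\nu+\frac32\Big)\alpha^2\Big].
$$
Subtracting this from the integrand of \eqref{eq:H0} leaves
$$
\frac a2\Big[|S|^2+\alpha^2\big(3+2\nu-\nu^2+2m\nu p-m^2|U|^2\big)\Big].
$$
Using $3+2\nu-\nu^2=6m\alpha-\frac94m^2\alpha^2$ and $6mq=2m^2(1+q^2)$, we compute
$$
3+2\nu-\nu^2+2m\nu p=6mq-\frac34m^2(q-p)(3q+p)=m^2\Big[2-q^2+\frac34(p+q)^2\Big].
$$
This proves \eqref{eq:bochner}.

Assume now that $\|\nabla f\|_{L^\infty}\le1$. Then $(p,q)\in[-1,1]^2$ and
\begin{equation}\label{eq:H1}
\cH\ge c\int\big(|S|^2+\Xi\,\alpha^2\big)\frac{dh}{|h|^3},\qquad \Xi=m^2\Big[1-q^2+\frac34(p+q)^2\Big]\ge0.
\end{equation}
The function $\Xi$ vanishes only where $q=0$ or $q=-p=\pm1$. To cover these points, note that
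$$
r\p_r\alpha=\beta\alpha+\hat h\cdot S,\qquad \beta=\nu-1-mp=2-\frac32mq+\frac12mp,
$$
and use \eqref{eq:null} with $W=q^2-1$. This gives
\begin{equation}\label{eq:Z}
\int Z\alpha^2\frac{dh}{|h|^3}=2\int(q^2-1+q\alpha)\,\alpha\,\hat h\cdot S\frac{dh}{|h|^3},\qquad Z=q^2-1-2\beta(q^2-1+q\alpha).
\end{equation}
If $q=0$, then $\beta=2$ and $Z=3$. If $q=-p=\pm1$, then $\beta=-1$ and $Z=4$. By compactness, $Z+C\,\Xi\ge1$ on $[-1,1]^2$ for some $C$. From \eqref{eq:H1}, \eqref{eq:Z} and the Cauchy--Schwarz inequality we get $\cE[f]\le C\cE[f]^{1/2}\cH^{1/2}+C\cH$, and so $\cE[f]\le C\cH$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo1}]
For later use we prove the theorem for smooth periodic solutions of
\begin{equation}\label{eq:visc}
\p_tf=\cL f+\varepsilon\Delta f,\qquad\varepsilon\ge0.
\end{equation}
The right-hand side is nonpositive at a maximum of $f$ and nonnegative at a minimum. This gives the first part of \eqref{eq:decay1}.

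Let $v=|\nabla f|^2/2$ and $A(t)=\|\nabla f(t)\|_{L^\infty}$. As long as $A\le1$, Lemma \ref{lem:bochner} gives
\begin{equation}\label{eq:sub}
\p_tv-\cL v-\varepsilon\Delta v\le-c\,\cE[f].
\end{equation}
Evaluating at a maximum point of $v$ and using Lemma \ref{lem:lower}, we find, whenever $A>0$,
$$
A'(t)\le-\mu\frac{A(t)^2}{\osc f(t)}.
$$
In particular $A(t)\le A(0)<1$ for all times. To obtain \eqref{eq:decay1} and \eqref{eq:decay2}, we insert the bounds $\osc f(t)\le\osc f_0$ and $\osc f(t)\le LA(t)$ respectively, and integrate.
\end{proof}

\section{Decay in $\dot W^{k,\infty}$}
We write $A_k(t)=\|\nabla^kf(t)\|_{L^\infty}$. The following lemma adapts to our setting the curvature estimate of \cite{CGSV}.

\begin{lemma}\label{lem:der}
Let $f$ be a smooth periodic solution of \eqref{eq:visc} with $|\nabla f|\le1$. Then
\begin{equation}\label{eq:A2}
A_2'\le-cA_2^2+CA_2\|\cD[\nabla f]\|_{L^\infty}\le CA_2^2.
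\end{equation}
If $k\ge3$ and $A_2,\dots,A_{k-1}\le M$, then
\begin{equation}\label{eq:Ak}
A_k'\le-c_{k,M}A_k^2+C_{k,M}.
\end{equation}
The constants do not depend on $\varepsilon$.
\end{lemma}

\begin{proof}
Let $D_i=\cD[\nabla^if]$. From $|\delta_h\nabla^if|\le\min(A_{i+1}|h|,2A_i)$ we get $D_i\le CA_iA_{i+1}$, which gives the second inequality in \eqref{eq:A2}. We have $\p_t\nabla^kf=(\cL+\varepsilon\Delta)\nabla^kf+T_k$, where $T_k$ is a finite sum of terms
\begin{equation}\label{eq:terms}
\int a^{(l)}(q)\,E_h\nabla^jf\otimes\Delta_h\nabla^{i_1}f\otimes\dots\otimes\Delta_h\nabla^{i_l}f\,\frac{dh}{|h|^2}
\end{equation}
with $l\ge1$, $j\ge0$, $i_1\ge\dots\ge i_l\ge1$ and $j+i_1+\dots+i_l=k$. By the Cauchy--Schwarz inequality and Lemma \ref{lem:lower}, such a term is bounded by $C_k(D_{j+1}D_{i_1})^{1/2}\prod_{n\ge2}A_{i_n+1}$. At a maximum point of $|\nabla^kf|$, \eqref{eq:carre} and Lemma \ref{lem:lower} give
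$$
A_kA_k'\le-cD_k+A_k|T_k|,\qquad D_k\ge\frac{A_k^3}{4A_{k-1}}.
$$
For $k=2$ we have $|T_2|\le C(D_1D_2)^{1/2}+CA_2D_1$, and \eqref{eq:A2} follows from Young's inequality.

For $k\ge3$ we have $i_n+1\le k-1$ when $n\ge2$. Moreover, either $\{j+1,i_1\}=\{1,k\}$ or both indices are at most $k-1$. Hence $|T_k|\le C_{k,M}(D_k^{1/2}+A_k+1)$, and Young's inequality gives \eqref{eq:Ak}.
\end{proof}

To exploit \eqref{eq:A2} we need a modulus of continuity for $\nabla f$. We cannot argue on the directional derivatives as in \cite{Cam3D}, because $K$ changes sign. We use instead that $f$ and $|\nabla f|^2$ are governed by the same operator $\cL$, whose kernel is positive.

\begin{proof}[Proof of Theorem \ref{teo2}]
In Steps 1--3 we show that for every $\eta>0$ there is $\theta=\theta(\eta)>0$ such that
\begin{equation}\label{eq:modulus}
|\nabla f(x,t_0)-\nabla f(x_0,t_0)|\le2\eta\qquad\text{if }\ |x-x_0|\le\theta t_0,\quad 0<t_0\le T.
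\end{equation}
Fix $(x_0,t_0)$. Let $\cL^r$ be the part $|h|<r$ of the integral defining $\cL$. Then
\begin{equation}\label{eq:split}
\cL g=\cL^rg+\int_{|h|>r}\delta_hg\;a(q)\frac{dh}{|h|^3}-b_r\cdot\nabla g,\qquad b_r=\int_{|h|>r}h\,(a(q)-1)\frac{dh}{|h|^3}.
\end{equation}
If $w=f-P\cdot x$ with $|P|\le1$, then $w$ is $2$-Lipschitz and $E_hw=E_hf$. Hence, for every $r>0$,
\begin{equation}\label{eq:w}
\p_tw=\cL^rw+\gamma_r-b_r\cdot\nabla w,\qquad\gamma_r=\text{P.V.}\int_{|h|>r}\delta_hw\;a(q)\frac{dh}{|h|^3}.
\end{equation}
Since $|\nabla_xa(q)|\le C/|h|$, we have
\begin{equation}\label{eq:drift}
|\nabla b_r|+|\nabla\gamma_r|\le \frac Cr,\qquad|b_r-b_{R}|\le C\Big|\log\frac Rr\Big|.
\end{equation}
The drifts $b_r$ are not uniformly bounded, so we follow their flows, as in \cite{CaV}. For $0<r\le t_0$ define
$$
X_r'=b_r(X_r,t),\quad X_r(t_0)=x_0,\qquad Q_r=\{(x,t):\ 0\le t_0-t\le r,\ |x-X_r(t)|\le r\}.
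$$
By \eqref{eq:drift} and Gr\"onwall's lemma, $|X_r(t)-X_{Nr}(t)|\le Cr\log N$ for $0\le t_0-t\le r\le Nr\le t_0$. Thus, for all $N$ larger than a universal constant,
\begin{equation}\label{eq:nested}
(x,t)\in Q_r\quad\Longrightarrow\quad|x-X_{Nr}(t)|\le Nr/2.
\end{equation}

\medskip
\textbf{Step 1 (A point of small dissipation):} We claim that there is a universal $\tau\in(0,1/2)$ with the following property. For each $\lambda\in(0,1)$ there are a radius $r\in[\theta t_0,t_0]$, with $\theta=\theta(\lambda)>0$, and a point $(x_1,t_1)\in Q_r$ such that
\begin{equation}\label{eq:step1}
t_1\le t_0-\tau r,\qquad\cE[f](x_1,t_1)\le C\lambda/r.
\end{equation}
We evaluate \eqref{eq:sub} at an approximate maximum of $v=|\nabla f|^2/2$, in the spirit of the Omori--Yau principle \cite{Yau}.

Take $N\ge\max(1/\lambda,1/\tau)$ such that \eqref{eq:nested} holds, and let $V(r)=\max_{Q_r}v\in[0,1/2]$. The sequence $V(t_0N^{-2j})$ is nonincreasing. Hence there is an integer $0\le j\le1/\lambda$ such that $r=t_0N^{-2j-1}$ satisfies
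$$
V(Nr)-V(r/N)<\lambda/2.
$$
Fix a smooth $\chi:\RR^2\to[0,1]$ with $\chi=0$ on $B_{1/2}(0)$ and $\chi=1$ outside $B_1(0)$. Fix also $\zeta\in C^1([0,1])$ with $\zeta(s)=-s/(4\tau)$ on $[0,\tau]$, $\zeta\ge-1/2$ and $\zeta(1)=1$. Put
$$
\varphi(x,t)=\chi\Big(\frac{x-X_r(t)}r\Big)+\zeta\Big(\frac{t_0-t}r\Big),
$$
and let $(x_1,t_1)$ maximize $v-\lambda\varphi$ over $Q_{Nr}\cap\{t\ge t_0-r\}$.

By \eqref{eq:nested}, $\varphi\le0$ on $Q_{r/N}$, so the maximum is larger than $V(Nr)-\lambda/2$. It follows that $\varphi(x_1,t_1)<1/2$, and therefore $|x_1-X_r(t_1)|<r$ and $t_1>t_0-r$. Using \eqref{eq:nested} again, at $(x_1,t_1)$ we have
$$
\p_tv\ge\lambda\p_t\varphi,\qquad\nabla v=\lambda\nabla\varphi,\qquad\delta_hv\le\lambda\delta_h\varphi\quad\text{for }|h|\le Nr/2.
$$
Then \eqref{eq:sub}, \eqref{eq:split} and \eqref{eq:drift} give, at this point,
\begin{align*}
0\le c\,\cE[f]&\le\lambda(\cL\varphi-\p_t\varphi)+\frac C{Nr}\\
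&\le\frac\lambda r(C+\zeta')+\lambda\big(b_r(X_r)-b_r(x_1)\big)\cdot\nabla\varphi\le\frac\lambda r\Big(C_0+\zeta'\Big(\frac{t_0-t_1}r\Big)\Big),
\end{align*}
where $C_0\geq1$ depends only on $\chi$. We choose $\tau=1/(8C_0)$. The right-hand side would be negative if $t_0-t_1\le\tau r$, and \eqref{eq:step1} follows.

From now on we rescale so that $r=1$, and we set
$$
X=X_1,\qquad P=\nabla f(x_1,t_1),\qquad w=f-P\cdot x.
$$

\medskip
\textbf{Step 2 (Propagation of flatness):} Let $\kappa\in(0,1)$. We claim that, if $\lambda$ is small in terms of $\kappa$, there is a function $\ell(t)$ such that
\begin{equation}\label{eq:step2}
|w(x,t)-\ell(t)|\le C\big(\kappa+\kappa^3|x-X(t)|^2\big),\qquad x\in\RR^2,\quad t_1\le t\le t_0.
\end{equation}
By \eqref{eq:step1}, $\int|\delta_hw(x_1,t_1)|^2|h|^{-5}dh\le C\lambda$. Since $w$ is $2$-Lipschitz, for small $\lambda$ we get $|\delta_hw(x_1,t_1)|\le\kappa$ when $|h|\le8\kappa^{-3}$. For larger $h$ we have $|x_1+h-X(t_1)|\ge|h|/2$ and $2|h|\le\kappa^3|h|^2/4$. Thus
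$$
|w(x,t_1)-w(x_1,t_1)|\le\kappa+\kappa^3|x-X(t_1)|^2\qquad\text{for all }x.
$$
Let $R=\kappa^{-2}$ and $z=x-X(t)$, and define
$$
\ell'(t)=\gamma_R(X(t),t),\quad\ell(t_1)=w(x_1,t_1),\qquad\Gamma(x,t)=2e^{\Lambda(t-t_1)}(\kappa+\kappa^3|z|^2).
$$
Suppose that $w-\ell<\Gamma$ fails somewhere. As $w$ grows linearly, there is a first time and a point of contact. There $\nabla w=\nabla\Gamma$ and $\delta_hw\le\delta_h\Gamma$, so \eqref{eq:w} gives
$$
\p_t\Gamma\le\p_tw-\ell'\le\cL^1\Gamma+\int_{1<|h|<R}\delta_h\Gamma\;a(q)\frac{dh}{|h|^3}+\gamma_R(x)-\gamma_R(X)-b_1(x)\cdot\nabla\Gamma.
$$
Since $\p_t\Gamma=\Lambda\Gamma-b_1(X)\cdot\nabla\Gamma$, we deduce from \eqref{eq:drift} that
$$
\Lambda\Gamma\le Ce^{\Lambda(t-t_1)}\kappa^3\big(R+|z|\log R+|z|^2\big)+\frac{C|z|}R\le Ce^{\Lambda(t-t_1)}\big(\kappa+\kappa^2|z|+\kappa^3|z|^2\big)\le C\Gamma.
$$
This is impossible if $\Lambda$ is a large universal constant. The same argument applies to $\ell-w$, and \eqref{eq:step2} follows because $t_0-t_1\le1$.

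\medskip
\textbf{Step 3 (From flatness to small oscillation of the slope):} Let $\eta$ be smaller than a universal constant. We claim that, if $\kappa$ is small in terms of $\eta$, then
\begin{equation}\label{eq:step3}
|\nabla w(\bar x,t_0)|\le\eta\qquad\text{for }|\bar x-x_0|\le1.
\end{equation}
After undoing the scaling, this is enough for \eqref{eq:modulus}. We use the doubling of variables of Ishii \& Lions \cite{IL}.

Let $Y(t)=X(t)+\bar x-x_0$ and $\omega(s)=s-\frac14s^{5/4}$, so that $\frac12\le\omega'\le1$ on $[0,2]$. It suffices to show that
$$
\Theta(x,y,t)=w(x,t)-w(y,t)-\eta\,\omega(|x-y|)-|x-Y(t)|^2-(t_0-t)^2
$$
is nonpositive for $t_0-\tau\le t\le t_0$ and $x,y\in\overline{B_1(Y(t))}$. Indeed, we may then take $t=t_0$, $x=\bar x$ and let $y\to\bar x$.

Suppose that $\Theta$ has a positive maximum at $(x,y,t)$. Then $s=|x-y|>0$. By \eqref{eq:step2} and the Lipschitz bound,
$$
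s\le C\kappa/\eta,\qquad|x-Y(t)|^2+(t_0-t)^2\le2s.
$$
So $s$ is as small as we like in terms of $\eta$. In particular $t>t_0-\tau$, and the discs of radius $\sqrt s$ about $x$ and $y$ lie inside $B_1(Y(t))$. Put $n=(x-y)/s$ and $\xi=2(x-Y(t))$, so that $|\xi|\le3\sqrt s$. The first order conditions are
$$
\nabla w(y)=\eta\omega'(s)n,\qquad\nabla w(x)=\nabla w(y)+\xi,\qquad \p_tw(x)-\p_tw(y)+\xi\cdot b_1(X)+2(t_0-t)\ge0.
$$
We insert \eqref{eq:w} with $r=\sqrt s$. By \eqref{eq:drift}, $b_{\sqrt s}$ and $\gamma_{\sqrt s}$ vary by at most $C\sqrt s$ between $x$ and $y$, and $|b_{\sqrt s}(x)-b_1(X)|\le C\log(1/s)$. Therefore
\begin{equation}\label{eq:IL1}
I:=\cL^{\sqrt s}w(x)-\cL^{\sqrt s}w(y)\ge-C\sqrt s\log(1/s).
\end{equation}

We now bound $I$ from above. For $|h|<\sqrt s$ set
$$
\alpha_-=E_hw(x)-|h|,\qquad\alpha_+=E_hw(y),\qquad\sigma(h)=\frac{\omega(|sn+h|)-\omega(s)-\omega'(s)\,n\cdot h}{|h|}.
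$$
Comparing $\Theta(x,y,t)$ with its values at $(x+h,y+h,t)$, $(x+h,y,t)$ and $(x,y+h,t)$, we obtain
\begin{equation}\label{eq:touch}
G:=\alpha_+-\alpha_-\ge0,\qquad\alpha_-\le\eta\sigma(h),\qquad\alpha_+\ge-\eta\sigma(-h).
\end{equation}
Since $|\sigma(h)|\le C\min(1,|h|/s)$, the interval $[\alpha_-,\alpha_+]\subset[-3,3]$ contains a point $\alpha_0$ with $|\alpha_0|\le C\eta\min(1,|h|/s)$. Let $p_y=\hat h\cdot\nabla f(y)$ and $F(\alpha)=\alpha\,a(p_y+\alpha)$. For $|\alpha|\le3$ and small $\eta$,
$$
\frac{F(\alpha)-F(\alpha_0)}{\alpha-\alpha_0}=a(p_y+\alpha)+\alpha_0\frac{a(p_y+\alpha)-a(p_y+\alpha_0)}{\alpha-\alpha_0}\ge a(4)-C\eta\ge c.
$$
Hence $F(\alpha_+)-F(\alpha_-)\ge cG$. (For nearly horizontal tangent planes this observation is due to Cameron \cite{CamEv}.) As $\hat h\cdot\nabla f(x)=p_y+\hat h\cdot\xi$, the integrand of $I$ with respect to $|h|^{-2}dh$ is
\begin{align*}
(\alpha_-+|h|)\,a\big(p_y+\hat h\cdot\xi+\alpha_-+|h|\big)-F(\alpha_+)&\le F(\alpha_-)-F(\alpha_+)+C|h|+C|\xi||\alpha_-|\\
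&\le-cG+C|h|+C\sqrt s\,(G+|\alpha_0|).
\end{align*}
For small $s$ it follows that
\begin{equation}\label{eq:IL2}
I\le-c\int_{|h|<\sqrt s}G\frac{dh}{|h|^2}+C\sqrt s\log(1/s).
\end{equation}
Write $h=h_1n+h_\perp$ with $h_\perp\cdot n=0$. If $|h|\le s/2$, then $|sn\pm h|\le s\pm h_1+|h_\perp|^2/s$. By \eqref{eq:touch} and $\omega''(s)=-\frac5{64}s^{-3/4}$,
$$
|h|\,G\ge-\eta|h|\big(\sigma(h)+\sigma(-h)\big)\ge\eta\big(cs^{-3/4}h_1^2-2s^{-1}|h_\perp|^2\big).
$$
Thus $G\ge c\eta s^{-3/4}|h|$ in the sector $|h|\le s/2$, $|h_\perp|\le c's^{1/8}|h|$, for a small $c'>0$. Since $G\geq 0$ elsewhere, the integral in \eqref{eq:IL2} is at least $c\eta s^{3/8}$. Combining this with \eqref{eq:IL1}, we find
$$
\eta s^{3/8}\le Cs^{1/2}\log(1/s),
$$
which is false for small $s$. This proves \eqref{eq:step3} and \eqref{eq:modulus}.

\medskip
\textbf{Step 4 (Higher derivatives):} By \eqref{eq:modulus},
$$
\cD[\nabla f]\le\int\min(A_2|h|,2\eta)^2\frac{dh}{|h|^3}+4\int_{|h|>\theta t}\frac{dh}{|h|^3}\le C\eta A_2+\frac C{\theta t}.
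$$
We fix $\eta$ small and universal. Then \eqref{eq:A2} gives $A_2'\le-cA_2^2+CA_2/t$. The function $y=tA_2$ satisfies $y(0)=0$ and $ty'\le y(1+C-cy)$, so $y\le(1+C)/c$. This is \eqref{eq:smoothing} for $k=2$.

For $k\ge3$ we argue by induction, and by scaling we may take $t=1$. On $[1/2,1]$ the quantities $A_2,\dots,A_{k-1}$ are bounded in terms of $k$. The Riccati inequality \eqref{eq:Ak} then gives $A_k(1)\le C_k$, whatever the value of $A_k(1/2)$.
\end{proof}

\section{Contraction in $L^2$}
Although the kernel \eqref{eq:K} changes sign, its quadratic form is nonnegative on every line. We prove this by comparing it with an average of logarithmic energies.

\begin{lemma}\label{lem:form}
Let $F:\RR\to\RR$ be $1$-Lipschitz and let $\phi:\RR\to\RR$ be Lipschitz with compact support. Put $q=\frac{F(y)-F(x)}{y-x}$ and $K(x,y)=a(q)+(q-F'(x))a'(q)$. Then
$$
\iint_{\RR^2}K(x,y)\frac{(\phi(y)-\phi(x))^2}{(y-x)^2}\,dx\,dy\ge0.
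$$
\end{lemma}

\begin{proof}
Since $|K|\le C$, mollification allows us to assume that $F$ and $\phi$ are smooth. Let $p=F'(x)$ and $p'=F'(y)$. Exchanging $x$ and $y$, we may replace $K$ by
$$
K_s=\frac{1+\frac32q(p+p')-2q^2}{(1+q^2)^{5/2}}.
$$

\textbf{Step 1 (A pointwise inequality):} We claim that, for $p,p',q\in[-1,1]$,
\begin{equation}\label{eq:KK0}
K_s\ge\lambda_0K_0,\qquad K_0=1-2pp'+4q(p+p')-6q^2,\qquad\lambda_0=\frac13\Big(\frac23\Big)^{5/2}\in\Big(\frac19,\frac18\Big).
\end{equation}
Both sides are affine in $p$ and in $p'$, and are invariant under $(p,p',q)\mapsto-(p,p',q)$. So there are only two cases to check. If $p=-p'=\pm1$, then
$$
K_s-\lambda_0K_0=(1-2q^2)\big[(1+q^2)^{-5/2}-(3/2)^{-5/2}\big]\ge0.
$$
If $p=p'=-1$, then
$$
K_s-\lambda_0K_0=\frac{1-3q-2q^2}{(1+q^2)^{5/2}}+\lambda_0(1+8q+6q^2).
$$
For $q\in[-1,0]$ we have $1-3q-2q^2\ge1+q^2$ and $1+8q+6q^2\ge-5/3$, so this expression is at least $2^{-3/2}-5/24>0$. For $q\in[0,1]$, its product with $9(1+q^2)^{5/2}$ is at least
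\begin{align*}
9(1-3q-2q^2)+(1+8q+6q^2)\Big(1+\frac52q^2\Big)&=10-19q-\frac{19}2q^2+20q^3+15q^4\\
&=20q\Big(q-\frac12\Big)^2+15\Big(q^2-\frac14\Big)^2+2(3q-2)^2+\frac{17}{16}.
\end{align*}
This proves \eqref{eq:KK0}.

\textbf{Step 2 (The form with kernel $K_0$):} Let $\Psi=\log|y-x|+q^2$. From $\p_xq=\frac{q-p}{y-x}$ and $\p_yq=\frac{p'-q}{y-x}$ we get $\p_x\p_y\Psi=K_0/(y-x)^2$ off the diagonal. We integrate by parts twice on $[-R,R]^2$. Since $|\nabla\Psi|\le C/|y-x|$ and $\int\phi\phi'=0$, the diagonal does not contribute and the boundary terms are $O(1/R)$. Hence
\begin{equation}\label{eq:logenergy}
\iint K_0\frac{(\phi(y)-\phi(x))^2}{(y-x)^2}\,dx\,dy=-2\iint\Psi(x,y)\,\phi'(x)\phi'(y)\,dx\,dy.
\end{equation}
The logarithmic potential of the semicircle law $d\varsigma(\zeta)=\frac2\pi\sqrt{1-\zeta^2}\,d\zeta$ on $[-1,1]$ is (see \cite{ST})
$$
\int\log|q-\zeta|\,d\varsigma(\zeta)=q^2-\frac12-\log2,\qquad|q|\le1.
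$$
Thus, with $F_\zeta(x)=F(x)-\zeta x$,
$$
\Psi(x,y)=\frac12+\log2+\int\log|F_\zeta(y)-F_\zeta(x)|\,d\varsigma(\zeta).
$$
For $\epsilon>0$ we have $\log(1+z^2/\epsilon^2)=2\int_0^\infty(1-\cos\xi z)e^{-\epsilon\xi}\,d\xi/\xi$. As $\int\phi'=0$, this gives
$$
\iint\log\big(\epsilon^2+|F_\zeta(y)-F_\zeta(x)|^2\big)\phi'(x)\phi'(y)\,dx\,dy=-2\int_0^\infty\Big|\int e^{i\xi F_\zeta}\phi'\,dx\Big|^2e^{-\epsilon\xi}\frac{d\xi}\xi\le0.
$$
We integrate in $\zeta$ and let $\epsilon\to0$. Dominated convergence applies, because $\log|y-x|+\log|q-\zeta|$ is locally integrable for $dx\,dy\,d\varsigma$. Therefore \eqref{eq:logenergy} is nonnegative, and the lemma follows from \eqref{eq:KK0}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo3}]
In this proof the constants may depend on $\|f\|_{L^\infty}$ and $\|g\|_{L^\infty}$. Let $w=f-g$, let $R\ge2$, and put $f_s=sf+(1-s)g$, so that $|\nabla f_s|\le1$ for $0\le s\le1$. Writing $h=y-x$, define
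$$
\bar a(x,y)=\int_0^1a(\Delta_hf_s(x))\,ds,\qquad\cQ(w,\psi)=\iint_{|h|<R^2}\bar a\,\frac{h\cdot\nabla\psi(x)}{|h|^3}\big(w(y)-w(x)\big)\,dx\,dy.
$$
Then $0<\bar a\le1$, $|\nabla_x\bar a|\le C/|h|$ and $\cQ(w,\psi)=\int\nabla\psi\cdot(J_{R^2}(f)-J_{R^2}(g))\,dx$.

Let $\chi_0$ be a smooth cutoff with $0\le\chi_0\le1$, equal to $1$ on $B_R(0)$, supported in $B_{2R}(0)$ and with $|\nabla\chi_0|\le2/R$. Set
$$
Y(t)=\sup_{z\in\RR^2}\|\chi_0(\cdot-z)w(t)\|_{L^2}<\infty.
$$
The $L^2$ norm of $w(t)$ on any disc of radius $2R$ is at most $CY(t)$. Fix $z$, and put $\chi=\chi_0(\cdot-z)$ and $\phi=\chi w$. By \eqref{eq:tail}, $\p_tw\in L^\infty(0,T;H^{-1}_{loc})$, so we may test the equation with $\chi^2w$. Using \eqref{eq:tail} with $r=R^2$, we obtain
\begin{equation}\label{eq:energy}
\frac12\frac d{dt}\|\phi\|_{L^2}^2\le-\cQ(w,\chi\phi)+\frac{CY}R=-\cQ(\phi,\phi)-I_1+I_2+\frac{CY}R,
\end{equation}
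where
\begin{align*}
I_1&=\iint_{|h|<R^2}\bar a\,\frac{h\cdot\nabla\chi(x)}{|h|^3}\,\phi(x)\big(w(y)-w(x)\big)\,dx\,dy,\\
I_2&=\iint_{|h|<R^2}\nabla\phi(x)\cdot H(x,y)\,w(y)\,dx\,dy,\qquad H=\bar a\,\frac h{|h|^3}\big(\chi(y)-\chi(x)\big).
\end{align*}

\textbf{Step 1 (The main term):} Polar coordinates in $h$ give
$$
\cQ(\phi,\phi)=\frac12\int_0^1\int_{S^1}\int_{e^\perp}\Big\{\iint_{|y-x|<R^2}a(q)\,\phi'(x)\frac{\phi(y)-\phi(x)}{y-x}\,dx\,dy\Big\}\,dz'\,de\,ds.
$$
Inside the braces $x$ and $y$ are real, $\phi$ and $F=f_s$ are restricted to the line $z'+\RR e$, and $q$ is as in Lemma \ref{lem:form}; recall that $a$ is even. We integrate by parts in $x$, using
$$
\phi'(x)(\phi(y)-\phi(x))=-\frac12\p_x(\phi(y)-\phi(x))^2,\qquad \p_x\frac{a(q)}{y-x}=\frac{K(x,y)}{(y-x)^2}.
$$
The boundary terms at $x=y\pm R^2$ are nonnegative. By Lemma \ref{lem:form}, the expression in braces is therefore at least
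$$
-\frac12\iint_{|y-x|>R^2}K\frac{(\phi(y)-\phi(x))^2}{(y-x)^2}\,dx\,dy\ge-\frac C{R^2}\int_\RR\phi^2.
$$
Hence $\cQ(\phi,\phi)\ge-CY^2/R^2$.

\textbf{Step 2 (The commutators):} Since $\|\delta_hw\|_{L^2(B_{2R}(z))}\le C\min(R|h|,Y)$, splitting at $|h|=1/R$ gives
$$
|I_1|\le\frac{CY}R(1+Y\log R).
$$
For $I_2$ we use the bounds
$$
|H|\le\frac C{R|h|},\qquad|\nabla_xH|\le\frac C{R|h|^2},\qquad\|\nabla\phi\|_{L^2}\le CR.
$$
The region $|h|<1/R$ contributes at most $CY/R$. In the region $1/R<|h|<R^2$ we integrate by parts in $x$, with $y$ fixed. For every $h$ we have $\int|\phi(x)||w(x+h)|\,dx\le CY^2$. So each of the two boundary circles contributes at most $CY^2/R$, and the interior term at most $CY^2R^{-1}\log R$.

\textbf{Step 3 (Conclusion):} We integrate \eqref{eq:energy} in time and take the supremum in $z$. This gives
$$
Y(t)^2\le\|w(0)\|_{L^2}^2+C\frac{\log R}R\int_0^t(1+Y^2).
$$
By Gr\"onwall's lemma,
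$$
1+\|w(t)\|^2_{L^2(B_R(0))}\le\big(1+\|w(0)\|_{L^2}^2\big)\exp\Big(Ct\frac{\log R}R\Big),
$$
and we let $R\to\infty$.
\end{proof}

\section{Global existence and uniqueness}
As in \cite{AG,Cam3D} we regularize by adding viscosity, which respects the pointwise estimates. We remove the viscosity on a short time interval, and then continue the solution with Theorem \ref{teo2}.

\begin{proof}[Proof of Theorem \ref{teo4}]
Uniqueness follows from Theorem \ref{teo3}. Constants are solutions, so we assume that the datum is not constant.

\textbf{Step 1 (The regularized problem):} Let $f_0$ be smooth and periodic with $\|\nabla f_0\|_{L^\infty}<1$, and consider \eqref{eq:visc} with $0<\varepsilon\le1$. The tensor $\nabla^k(\cL f)$ is the sum of $\cL\nabla^kf$ and the terms \eqref{eq:terms}. For $|h|<1$ we estimate these with $|E_hg|\le C|h|^{1/2}\|g\|_{C^{1,1/2}}$, and for $|h|>1$ with \eqref{eq:split} and $|\Delta_hg|\le2\|g\|_{L^\infty}/|h|$. We find, for $k\ge1$, that $f\mapsto\cL f$ is Lipschitz from bounded sets of $C^{k+1,1/2}$ into $C^k$, and that
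$$
\|\cL f\|_{C^k}\le C\big(k,\|f\|_{C^{k,1/2}}\big)\big(1+\|f\|_{C^{k+1,1/2}}\big).
$$
The heat semigroup $e^{\varepsilon t\Delta}$ maps $C^k$ into $C^{k+1,1/2}$ with norm $O((\varepsilon t)^{-3/4})$ as $t\to0$. Duhamel's formula and the contraction principle give a local solution in $C^{2,1/2}$. The last estimate is linear in the highest norm, so the solution is smooth, and can be continued, as long as its $C^{2,1/2}$ norm stays bounded.

\textbf{Step 2 (Global smooth solutions):} By Theorem \ref{teo1}, which we proved for \eqref{eq:visc}, these solutions satisfy $|f|\le\|f_0\|_{L^\infty}$ and $|\nabla f|<1$. By Lemma \ref{lem:der}, they exist on $[0,T_0]$ with $T_0=c/A_2(0)$, and each $A_k$ is bounded there uniformly in $\varepsilon$. The equation then bounds $\p_t\nabla^kf$. Letting $\varepsilon\to0$ along a subsequence, the Arzel\`a--Ascoli theorem gives a smooth periodic solution of \eqref{eq:muskat} on $[0,T_0]$.

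Suppose that a smooth periodic solution has been constructed on $[0,T]$. By Theorems \ref{teo1} and \ref{teo2}, $A_1(T)<1$ and $A_2(T)\le C_2/T$. Restarting from time $T$, we extend it to $[0,(1+c/C_2)T]$. Iterating, we obtain a global solution.

\textbf{Step 3 (Passing to the limit):} Let now $f_0$ be as in the statement. Let $\pi_n$ be the $4n$-periodic triangular wave equal to the identity on $[-n,n]$. We define $f_0^n$ by mollifying
$$
\Big(1-\frac1n\Big)f_0\big(\pi_n(x_1),\pi_n(x_2)\big)
$$
at scale $1/n$. If $f_0$ is already $L\ZZ^2$-periodic, we omit $\pi_n$. The functions $f_0^n$ are smooth and periodic, they converge to $f_0$ locally uniformly, and
$$
\Big(1-\frac1n\Big)\inf f_0\le f_0^n\le\Big(1-\frac1n\Big)\sup f_0,\qquad\|\nabla f_0^n\|_{L^\infty}\le\Big(1-\frac1n\Big)\|\nabla f_0\|_{L^\infty}.
$$
Let $f^n$ be the global solutions from Step 2. They are bounded in $W^{1,\infty}$, uniformly in $n$ and $t$. By \eqref{eq:tail}, $J_1(f^n)$ and $\p_tf^n-\nabla\cdot J_1(f^n)$ are uniformly bounded as well. Mollifying in space at scale $|t-s|^{1/2}$, we get
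$$
\|f^n(t)-f^n(s)\|_{L^\infty}\le C(1+\|f_0\|_{L^\infty})|t-s|^{1/2},\qquad|t-s|\le1.
$$
So a subsequence converges locally uniformly on $\RR^2\times[0,\infty)$ to a function $f$ with $f(\cdot,0)=f_0$.

For each $r$, $J_r(f^n)\to J_r(f)$ pointwise and boundedly. Since \eqref{eq:tail} holds uniformly in $n$, it follows that $\mathcal N(f^n)\to\mathcal N(f)$ as distributions. Thus $f$ is a weak solution. The bounds \eqref{eq:decay1} and \eqref{eq:smoothing} do not depend on the period and pass to the limit, and so does \eqref{eq:decay2} in the periodic case. By \eqref{eq:smoothing}, $f$ solves \eqref{eq:L} pointwise for $t>0$. Differentiating this equation repeatedly shows that $f$ is also smooth in time.
\end{proof}

\end{document}
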